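\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}

\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\re}{Re}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{conj}[lem]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\title{Low moments of quadratic character sums and better than square-root cancellation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In \cite{Harper-typical}, Harper showed that a typical character sum of length $x$ to a large prime modulus $r$ is $o(\sqrt x)$ when $x$ and $r/x$ tend to infinity. We prove the corresponding statement for quadratic characters, unconditionally and in the same range of lengths, both over fundamental discriminants and over prime moduli. We bound every moment of order $0<q\leq 2$ by the quantity predicted by the random multiplicative model. Over fundamental discriminants we also give lower bounds for every real $q>1$, which determine the order of magnitude for $1<q\le 2$.
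\end{abstract}

\maketitle

\section{Introduction}
Our aim is to understand how much cancellation occurs in the partial sums of a typical quadratic character. Let $D$ be large, and let $\cF$ be the set of fundamental discriminants $d$ with $D<|d|\leq 2D$. For $d\in \cF$, let $\chi_d=\left(\frac d\cdot\right)$ be the Kronecker symbol, and define
\[S_d(x):=\sum_{n\leq x}\chi_d(n),\qquad M_q(x;D):=\frac1{\#\cF}\sum_{d\in\cF}|S_d(x)|^q.\]

In \cite[Theorem 1]{Harper-typical}, Harper considers the family of all characters modulo a prime $r$. For $1\le x\le r$ and fixed $0<q<2$, he proves that
\begin{equation}\label{eq:harper}
\frac1{r-1}\sum_{\chi \bmod r}\Big|\sum_{n\leq x}\chi(n)\Big|^q\ll x^{q/2}\big(\log\log (10\min\{x,r/x\})\big)^{-q/4}.
\end{equation}
The saving comes from critical multiplicative chaos, as in his work on random multiplicative functions \cite{Harper-low}, and he obtains matching lower bounds for $x\le r^{0.499}$ in \cite{Harper-lower}. This family is unitary. Analogues of \eqref{eq:harper} for orthogonal families were found by Xu and Zheng \cite{XZ} and by Hamdan, Leung, and Wong \cite{HLW}.

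For the symplectic family of quadratic characters, the study of moments goes back to Jutila \cite{Jutila}. His mean-square estimate was refined by Armon \cite{Armon} to $M_2(x;D)\ll x\log D$, which gives
\begin{equation}\label{eq:armon}
M_q(x;D)\ll x^{q/2}(\log D)^{q/2},\qquad 0<q\le 2.
\end{equation}
Bounds of the shape \eqref{eq:harper} have been obtained in this family for short sums restricted to square-free $n$. Xu and Zheng \cite{XZ} announce such a bound for $x\ll D^{4/11-\varepsilon}$, and Nosal \cite[Theorem 1]{Nosal} proves one over prime moduli for $x\ll D^{0.49}$, proposing it as a step towards the full sum. The full sum behaves differently, since the squares alone contribute about $\sqrt x$. Let
\[\mathcal E_q(N):=\begin{cases}(\log\log 10N)^{-q/4}& 0<q<1,\\ (\log\log 10N)^{3/4}&q=1,\\ (\log 10N)^{q(q-1)/2}&q>1.\end{cases}\]
If $f$ is completely multiplicative and the $f(p)$ are independent uniform signs, then Atherfold, Gerspach, and Hamdan prove in \cite[Theorem 1.1]{AGH} that
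\begin{equation}\label{eq:AGH}
\E\Big|\sum_{n\leq x}f(n)\Big|^q\asymp x^{q/2}\mathcal E_q(x),\qquad 0<q\le 2.
\end{equation}

We show that the characters themselves obey the upper bound in \eqref{eq:AGH}, for all lengths up to the conductor. Throughout, we put
\[N:=\min\{x,D/x\}.\]

\begin{thm}\label{thm:upper}
Let $0<q\leq 2$ be fixed. Uniformly for $1\leq x\leq D$, we have
\[M_q(x;D)\ll x^{q/2}\mathcal E_q(N)\qquad\text{and}\qquad \frac{\log D}{D}\sum_{\substack{D<p\leq 2D\\ p \text{ prime}}}\Big|\sum_{n\leq x}\Big(\frac np\Big)\Big|^q\ll x^{q/2}\mathcal E_q(N).\]
\end{thm}

Markov's inequality with $q=1/2$ then answers the question of the typical size.

\begin{cor}
Suppose that $x$ and $D/x$ tend to infinity with $D$. Then $S_d(x)=o(\sqrt x)$ for almost all $d\in\cF$, and $\sum_{n\leq x}\left(\frac np\right)=o(\sqrt x)$ for almost all primes $D<p\leq 2D$.
\end{cor}

In particular, for almost all $p$ the non-squares $n\leq x$ contribute $-(1+o(1))\sqrt x$, as was observed for the random model in \cite{AGH}. In the other direction, we have the following result.

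\begin{thm}\label{thm:lower}
Let $q>1$ be a fixed real number. Uniformly for $1\leq x\leq D$, we have $M_q(x;D)\gg x^{q/2}\mathcal E_q(N)$. Consequently, for $1<q\leq 2$,
\[M_q(x;D)\asymp x^{q/2}(\log 10N)^{q(q-1)/2}.\]
\end{thm}

For integer moments and restricted ranges of $x$, lower bounds of this order are due to Toma \cite{Toma} and to Munsch and Toma \cite{MT}. See \cite{DWZZ} for high moments with multiplicative weights, and \cite{GZ, MT} for upper bounds on high moments under the Generalized Riemann Hypothesis.

\begin{rem}
If $x$ is fixed and $D\to\infty$, the average over primes in Theorem \ref{thm:upper} tends to the expectation in \eqref{eq:AGH}. Thus $\mathcal E_q$ cannot be replaced there by a function of smaller order. For $q\leq 1$ we do not prove lower bounds that are uniform in $x$, although we expect them to hold.
\end{rem}

\begin{conj}
For fixed $0<q\leq 1$ and all $1\le x\le D$, we have $M_q(x;D)\asymp x^{q/2}\mathcal E_q(N)$.
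\end{conj}

Several parts of our method have precedents. The barrier, and its detection by polynomials in short sums over primes, follow Harper \cite{Harper-low,Harper-typical}. A decomposition into frequency ranges near the central point is used for the random model in \cite{AGH}. We treat the small primes with the truncated exponentials of Radziwi\l\l{} and Soundararajan \cite{RS}, used as in \cite{HRS,HS}.

The main new difficulty is that quadratic characters are not orthogonal. Once $x$ reaches $\sqrt D$, off-diagonal terms are as large as the diagonal, and a direct comparison with the random model fails. We therefore decompose the character sum itself into frequency ranges, and evaluate weighted mean squares of the pieces through the twisted second moment of $L(s,\chi_d)$. All four main terms of that moment turn out to be controlled by the same random Euler product.

The sections are arranged in the following way. Section \ref{sec:prelim} collects estimates for prime sums and random walks, and Section \ref{sec:twisted} gives the twisted second moment. We construct our weights in Section \ref{sec:weights} and estimate the weighted mean squares in Section \ref{sec:freq}. Theorems \ref{thm:upper} and \ref{thm:lower} are proved in Sections \ref{sec:upper} and \ref{sec:lower}, respectively. Constants may depend on $q$, and $D$ is large in terms of $q$. The letter $p$ denotes a prime, and for a real variable $t$ we write $\tau=2+|t|$.

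\section{Some results on prime sums and random walks}\label{sec:prelim}

We begin with two auxiliary lemmas. Write $\zeta_P(s):=\zeta(s)\prod_{p\leq P}(1-p^{-s})$ and $\Lambda(u):=1+|\log u|$.

\begin{lem}\label{lem:primes}
Let $\lambda\geq1$, $y\geq e^\lambda$, $u>0$ and $t\in\mathbb R$. Then
\begin{align}
\sum_{p\leq e^\lambda}\frac{1-\cos(t\log p)}p&\leq 2\log(1+\lambda|t|)+O(1),\label{eq:cos1}\\
\sum_{e^\lambda<p\leq y}\frac{\cos(2u\lambda^{-1}\log p)}{p}&\ll\Lambda(u).\label{eq:cos2}
\end{align}
If $\eta=1/\log P$ is sufficiently small and $s=\sigma+it$ with $|\sigma|\leq2\eta$, then
\begin{equation}\label{eq:zetaP}
\zeta_P(1+s)\ll(1+\eta/|s|)\,\tau^{\max\{-\sigma,0\}/40}\log^2\tau.
\end{equation}
\end{lem}
\begin{proof}
For \eqref{eq:cos1}, the primes with $|t|\log p\leq1$ contribute $O(1)$, and Mertens' theorem bounds the rest. Next, Mertens' estimates give, uniformly for $y\ge2$ and $t\in\mathbb R$,
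\[\sum_{p\leq y}\frac{\cos(t\log p)}p=\log\Big|\zeta\Big(1+\frac1{\log y}+it\Big)\Big|+O(1).\]
For $0<\sigma\le 1$ we have $|\zeta(1+\sigma+it)|\asymp|\sigma+it|^{-1}$ if $|t|\leq2$, and $|\zeta(1+\sigma+it)|^{\pm1}\ll\log\tau$ if $|t|\geq2$ (see \cite[Theorem 6.7]{MV}). This proves \eqref{eq:cos2}. It also shows that $|\zeta_P(1+s)|\asymp|\zeta(1+s)/\zeta(1+\eta+it)|$. Now \eqref{eq:zetaP} follows from the same estimates and from Richert's bound \cite{Richert}, which states that $\zeta(1-v+it)\ll|t|^{100v^{3/2}}(\log|t|)^{2/3}$ for $0\leq v\leq\frac12$ and $|t|\geq2$.
\end{proof}

The second lemma is a ballot estimate. Finer results of this kind are given in \cite{DSW}. We include a proof in order to have the uniformity that we need.

\begin{lem}\label{lem:ballot}
Let $\xi_1,\dots,\xi_m$ be independent real random variables with $\E\xi_i=0$ and $\E\xi_i^4\leq C$, and put $s_n=\xi_1+\dots+\xi_n$. Let $a\geq1$, and suppose that $\E s_n^2\geq n/4$ for $a\leq n\leq m$. Then
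\[\mathbb P\big(s_n\leq a+n^{1/4}\text{ for all }n\leq m\big)\ll_C a/\sqrt m.\]
\end{lem}
\begin{proof}
Let $T$ be the first $n$ with $s_n>a+n^{1/4}$, or $T=\infty$ if there is none. Put $u_n=\mathbb P(T>n)$ and $H=\max_{n\leq m}\sqrt n\,u_n$. Let $a\le n\le m$. Since $\E s_n^4\ll n^2$, H\"older's inequality gives $\E s_n^-=\frac12\E|s_n|\gg\sqrt n$. Both $s_n^-$ and $\one_{T>n}$ are nonincreasing in each $\xi_i$, so they are positively correlated by Harris' inequality. Together with optional stopping, this gives
\[\sqrt n\,u_n\ll\E[s_n^-\one_{T>n}]\leq\E s_{T\wedge n}^-=\E s_{T\wedge n}^+\leq a+\E\big[(T\wedge n)^{1/4}+|\xi_{T\wedge n}|\big].\]
The event $T>2^k$ is independent of the maximum of $|\xi_i|$ over $2^k<i\leq\min\{2^{k+1},m\}$, and this maximum has expectation $O(2^{k/4})$. Hence the right-hand side is $\ll a+\sum_{2^k<n}2^{k/4}u_{2^k}$. For $n<a$ we have $\sqrt n\,u_n\leq a$ trivially. Thus
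\[H\ll a+\sum_{k\geq0}2^{k/4}\min\{1,2^{-k/2}H\}\ll a+H^{1/2},\]
and therefore $H\ll a$.
\end{proof}

\section{A complex analysis approach to the twisted second moment}\label{sec:twisted}

We use the model of Granville and Soundararajan \cite{GS}. Let $R$ be a random set which contains each prime $p$ independently with probability $1/(p+1)$. Put $X(p)=0$ for $p\in R$, let the remaining $X(p)$ be independent uniform signs, and extend $X$ completely multiplicatively. Sums over $d$ run over fundamental discriminants, including $d=1$. For either sign, M\"obius inversion and the P\'olya--Vinogradov inequality give the standard estimate (compare \cite[Lemma 4.1]{GS})
\begin{equation}\label{eq:orth}
\sum_{0<\pm d\leq y}\chi_d(n)=\frac3{\pi^2}\,y\,\E X(n)+O(y^{1/2}n^{1/4}\log 2n).
\end{equation}
We also need two results of Heath-Brown. By \cite[Corollary 2]{HB},
\begin{equation}\label{eq:HB}
\sum_{|d|\leq y}\Big|\sum_{n\leq z}a_n\chi_d(n)\Big|^2\ll_\varepsilon(yz)^\varepsilon(y+z)\sum_{n_1n_2=\square}|a_{n_1}a_{n_2}|.
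\end{equation}
His fourth moment bound \cite[Theorem 2]{HB} implies that
\begin{equation}\label{eq:HB2}
\sum_{1<|d|\leq y}|L(s,\chi_d)|^2\ll_\varepsilon y^{1+\varepsilon}|s|,\qquad \re s\geq\tfrac12.
\end{equation}

Fix the sign of $d$. The functional equation reads $L(\frac12+\alpha,\chi_d)=|d|^{-\alpha}\gamma(\alpha)L(\frac12-\alpha,\chi_d)$. Here $\gamma$ depends only on the sign, is holomorphic for $|\re\alpha|\le\frac14$, and satisfies $|\gamma(\sigma+it)|\asymp\tau^{-\sigma}$ there. For $\re\alpha,\re\beta>0$, let
\[Z_\ell(\alpha,\beta):=\sum_{n_1,n_2\geq1}\frac{\E X(n_1n_2\ell)}{n_1^{1/2+\alpha}n_2^{1/2+\beta}}.\]
By its Euler product, $Z_\ell$ is $\zeta(1+2\alpha)\zeta(1+2\beta)\zeta(1+\alpha+\beta)$ times a function holomorphic in $\re\alpha,\re\beta>-\frac14$.

The next formula is of a known type \cite{Sound,CS}. We need it for all fundamental discriminants and with large shifts, so we give a proof by the method of multiple Dirichlet series \cite{DGH,Cech}.

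\begin{prop}\label{prop:twisted}
There are absolute constants $0<\delta\le10^{-4}$ and $A\geq1$ with the following property. Let $\Phi$ be a fixed smooth function supported in $[\frac12,3]$. If $\ell\ge1$, $|\re\alpha|,|\re\beta|\leq\delta$ and $\alpha\beta(\alpha^2-\beta^2)\neq0$, then
\begin{align*}
&\sum_{\pm d>0}\Phi\Big(\frac{|d|}D\Big)\chi_d(\ell)L(\tfrac12+\alpha,\chi_d)L(\tfrac12+\beta,\chi_d)\\
&=\frac3{\pi^2}\int\Phi\Big(\frac yD\Big)\Big(Z_\ell(\alpha,\beta)+y^{-\alpha}\gamma(\alpha)Z_\ell(-\alpha,\beta)+y^{-\beta}\gamma(\beta)Z_\ell(\alpha,-\beta)\\
&\qquad\qquad+y^{-\alpha-\beta}\gamma(\alpha)\gamma(\beta)Z_\ell(-\alpha,-\beta)\Big)\mathrm dy+O\big(D^{1-\delta}\ell^A(1+|\alpha|+|\beta|)^A\big).
\end{align*}
\end{prop}

\begin{proof}
Consider
\[\cZ(\alpha,\beta,w):=\sum_{\pm d>0}\chi_d(\ell)L(\tfrac12+\alpha,\chi_d)L(\tfrac12+\beta,\chi_d)|d|^{-w}.\]
It satisfies $\cZ(\alpha,\beta,w)=\gamma(\alpha)\cZ(-\alpha,\beta,w+\alpha)$, and likewise in $\beta$. Our task is to continue it past $(0,0,1)$. In this proof all real parts are less than $11$, and the bounds omit fixed powers of $\ell(1+|\alpha|+|\beta|+|w|)$.

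Write $d=\kappa m$, with $m$ positive, odd and square-free, and $\kappa\in\{\pm1,\pm4,\pm8\}$. Both the condition that $\kappa m$ be fundamental and the value $\chi_d(2)$ depend only on $\kappa$ and on the class $m_0$ of $m$ modulo $8$. Let $\ell'$ be the odd part of $\ell$. After removing the Euler factors at $2$, we see that $\cZ$ is a finite combination, with bounded holomorphic coefficients for $\re\alpha,\re\beta>-\frac14$, of the series $\sum_{(a,2\ell)=1}\mu(a)a^{-2w}\mathcal Y_a$, where
\[\mathcal Y_a:=\sum_{\substack{m\ge1\\ m\equiv m_0 \bmod 8}}\ \sum_{(n_1n_2,2a)=1}\Big(\frac{\kappa m}r\Big)m^{-w}n_1^{-1/2-\alpha}n_2^{-1/2-\beta},\qquad r:=n_1n_2\ell'.\]
We claim that
\begin{equation}\label{eq:Ya}
(\alpha-\tfrac12)(\beta-\tfrac12)(w-1)(w+\alpha-1)(w+\beta-1)\mathcal Y_a
\end{equation}
is holomorphic and $O(a^{1/2})$ in each of the following regions, where $\varepsilon>0$ is small and fixed:
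\begin{enumerate}
\item $\re\alpha,\re\beta>0$ and $\re w>1+\varepsilon$,
\item $\re\alpha,\re\beta>10$ and $\re w>-5$,
\item $\re(\alpha+w),\re(\beta+w)>\frac34$ and $-5<\re w<-4$.
\end{enumerate}
In region (1), sum over $n_1,n_2$ first and use \eqref{eq:HB2}. In region (2), sum over $m$ first. This gives a combination of Hurwitz zeta functions of modulus $8r$, whose product with $w-1$ is $O(r^6)$. The sum over $n_1,n_2$ then converges absolutely.

To reach region (3), start in its intersection with region (2). For $g$ of period $8r$ and $\re w<0$, Hurwitz's formula gives
\[\sum_{m\geq1}\frac{g(m)}{m^w}=\frac{(2\pi)^{w-1}\Gamma(1-w)}{(8r)^{w}}\sum_{k\neq0}\frac{e^{-\mathrm{sgn}(k)\pi i(1-w)/2}}{|k|^{1-w}}\sum_{m\bmod 8r}g(m)e^{2\pi ikm/(8r)}.\]
In our case the Chinese remainder theorem shows that the last sum is a bounded function of $k$ and $r$ modulo $8$, times the Gauss sum $G_k(r)$ of \cite[Lemma 2.3]{Sound}. By that lemma, $G_k(r)/\sqrt r$ is multiplicative in the odd integer $r$. For $p\nmid k$ it equals $\left(\frac kp\right)$ at $p$ and vanishes at higher powers of $p$. For $p^b\Vert k$ it is at most $p^b$ in absolute value at every power of $p$.

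Expand the function of $r$ modulo $8$ into characters $\psi$. The sum over $n_1,n_2$ becomes
\[\sum_{(n_1n_2,2a)=1}\frac{\psi(r)G_k(r)/\sqrt r}{n_1^{\alpha+w}n_2^{\beta+w}}=L(\alpha+w,\chi)L(\beta+w,\chi)\,E,\qquad\chi=\psi\cdot\Big(\frac k\cdot\Big),\]
where $\chi$ has modulus $8|k|$. Comparing Euler factors, we find that $E$ is holomorphic and $O(|k|\,|ak\ell|^{1/2})$ in region (3). By the convexity bound, $(z-1)L(z,\chi)\ll|k|^{1/2}|z|^2$ for $\re z\geq\frac34$. Hence the sum over $k$ converges absolutely, and the claim follows.

Bochner's theorem \cite{Bochner} says that a holomorphic function on a tube over a connected open set extends to the tube over the convex hull. The extension takes no new values, since the theorem also applies to $1/(f-c)$ when $f$ omits $c$. We apply this after dividing by a power of $(\alpha+20)(\beta+20)(w+20)$. It follows that the claim about \eqref{eq:Ya} holds on the convex hull of the three regions.

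Since $0.99\,(0,0,1)+0.01\,(5,5,-4.2)=(0.05,0.05,0.948)$, for small $\varepsilon$ this hull contains the tube over a neighborhood of
\[\{(0.05,0.05,v):0.949\leq v\leq3\}.\]
The sum over $a$ converges on the part of the hull where $\re w>0.8$. Put
\[\Pi:=(w-1)(w+\alpha-1)(w+\beta-1)(w+\alpha+\beta-1).\]
Then $\Pi\cZ$ is holomorphic and polynomially bounded over a neighborhood of the above segment. By the two functional equations, which leave $\Pi$ invariant, the same holds over a neighborhood of $\{(-0.05,-0.05,v):1.049\leq v\leq3.1\}$. It also holds, by absolute convergence, for $|\re\alpha|,|\re\beta|<0.1$ and $2<\re w<4$, and this region connects the two segments. A second application of Bochner's theorem continues $\Pi\cZ$, with polynomial bounds, to the tube over a neighborhood of $\{(0,0,v):0.999\leq v\leq3\}$.

By \eqref{eq:orth}, the residue of $\cZ$ at $w=1$ is $\frac3{\pi^2}Z_\ell(\alpha,\beta)$ when $\re\alpha,\re\beta>10$. The slices $w=1$ of our two convex tubes are connected and overlap, so this remains true when $\re\alpha$ and $\re\beta$ are near $0$. The functional equations then give the residues at $w=1-\alpha$, $1-\beta$ and $1-\alpha-\beta$. To finish, express the sum in the statement by Mellin inversion on $\re w=3$, and move the contour to $\re w=0.999$.
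\end{proof}

\section{The polynomial weights}\label{sec:weights}

By a \emph{polynomial} we mean a finite sum $G=\sum_\ell g_\ell X(\ell)$ with real coefficients. We put
\[G(d):=\sum_\ell g_\ell\chi_d(\ell),\qquad Z_G:=\sum_\ell g_\ell Z_\ell,\qquad\|G\|:=\sum_\ell|g_\ell|\ell^A.\]
This norm is submultiplicative. We call $G$ \emph{short} if $\|G\|\leq D^{\delta/10}$, and \emph{nonnegative} if it is so for all values $X(p)\in\{0,\pm1\}$.

Let $\E_R$ denote expectation conditional on $R$, and let $\rho:=1+\sum_{p\in R}p^{-1/2}$. By independence, $\E e^{C\rho}<\infty$ for every $C$. We write $f\lesssim g$ when $f\ll e^{C\rho}g$ for some constant $C$.

Given $\lambda\geq4$, for the integers $v\geq0$ with $\lambda e^{-v}\geq\log2$ we set
\[I_v:=\{p:\lambda e^{-v-1}<\log p\leq\lambda e^{-v}\},\qquad K_v:=2v+2,\qquad Y_v:=\sum_{p\in I_v}\frac{X(p)}{\sqrt p}.\]
Note that $\sum_{p\in I_v}1/p\ll1$ and $\sum_vK_ve^{-v}\ll1$. Our first weight is a Brun--Hooley sieve \cite{FH}.

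\begin{lem}\label{lem:sieve}
There is a short nonnegative polynomial $\Theta$, whose value depends only on $R$, such that $\Theta(d)=\log D$ whenever $|d|>D$ is prime, and
\begin{equation}\label{eq:Theta}
\E[\Theta e^{C\rho}]\ll_C1\quad\text{for every }C\geq0.
\end{equation}
\end{lem}
\begin{proof}
Let $\lambda$ be a small constant multiple of $\log D$. Put $r_v=\sum_{p\in I_v}(1-X(p^2))=\#(R\cap I_v)$ and
\[\Theta=\log D\prod_v\frac{(r_v-1)\cdots(r_v-K_v)}{K_v!}.\]
Then $\|\Theta\|\leq e^{O(\lambda)}\log D$, so $\Theta$ is short. The $v$th factor equals $1$ if $r_v=0$, and lies in $[0,2^{2r_v-K_v}]$ otherwise. Its expectation against $\exp(C\sum_{p\in R\cap I_v}p^{-1/2})$ is therefore $\mathbb P(r_v=0)(1+O_C(2^{-K_v}))$. Taking the product over $v$ and using Mertens' theorem gives \eqref{eq:Theta}.
\end{proof}

From now on $\Theta$ denotes either this polynomial or the constant $1$, which also satisfies \eqref{eq:Theta}. This lets us treat both families at once. Write
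\[\langle f\rangle:=\frac1D\sum_{d\in\cF}\Theta(d)f(d).\]
By \eqref{eq:orth}, every short $G$ satisfies
\begin{equation}\label{eq:transfer}
\langle G\rangle=\frac6{\pi^2}\E[\Theta G]+O(D^{-1/4}).
\end{equation}

Next, let $Q=e^\lambda$ and $F_Q(\alpha):=\prod_{p\leq Q}(1-X(p)p^{-1/2-\alpha})^{-1}$. Let $E_K(y)=\sum_{i\leq K}y^i/i!$, which is positive on $\mathbb R$ for even $K$. Put $B=10(q+2)$. Put $s=\lceil q/(q-1)\rceil$ if $q>1$, and $s=1$ otherwise. For $|a|\leq q+2$, define
\[W_a:=\prod_v\Big(E_{K_v}(aY_v)+\Big(\frac{2BY_v}{K_v}\Big)^{sK_v}\Big),\qquad W^*:=\prod_vE_{K_v}((q-1)Y_v).\]
These polynomials are positive, have norm at most $e^{O(\lambda)}$, and involve only $\ell\leq e^{O(\lambda)}$.

\begin{lem}\label{lem:W}
We have $\E_RW_q\ll\lambda^{q^2/2}$. If $0<q\leq2$ and $|\sigma|\leq1/\lambda$, then
\begin{equation}\label{eq:Wup}
W_{q-2}^{q/2}W_q^{1-q/2}\gg1,\qquad\E_R\big[W_{q-2}|F_Q(\sigma+it)|^2\big]\lesssim\lambda^{q^2/2+1}(1+\lambda|t|)^8.
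\end{equation}
If $q>1$, then
\begin{equation}\label{eq:Wlow}
(W^*)^{q/(q-1)}\ll W_q,\qquad\E\Big[W^*\prod_{p\leq Q}\Big(1+\frac{X(p)}{\sqrt p}\Big)\Big]\gg\lambda^{(q^2-1)/2}.
\end{equation}
\end{lem}
\begin{proof}
If $|y|\leq K/B$, then $|ay|\le K/10$, and Taylor's theorem gives
\[|E_K(ay)e^{-ay}-1|\leq(e^{1.2}/10)^K\leq e^{-K}.\]
If $|y|>K/B$, then $(2B|y|/K)^K\geq\max\{1,E_K(ay)\}$. Applying these two facts factor by factor proves both pointwise inequalities.

Each $Y_v$ is a sum of independent symmetric variables whose squared bounds add up to $O(1)$. Under either $\E$ or $\E_R$, it has bounded exponential moments, and its $L^n$ norm is $O(\sqrt n)$. Hence the $v$th factor of $W_a$ differs from $e^{aY_v}$ by $O(2^{-K_v})$ in $L^2$. The same is true of $W^*$, with $a=q-1$.

Let $f_v$ be the part over $I_v$ of one of the products $1$, $|F_Q(\sigma+it)|^2$, or $\prod_{p\le Q}(1+X(p)/\sqrt p)$. Then $f_v$ is bounded in $L^2$, and $e^{aY_v}f_v$ has expectation $\asymp1$. So replacing $e^{aY_v}$ by the $v$th factor multiplies this expectation by $1+O(2^{-K_v})$. For the upper bounds we may therefore use $\prod_ve^{aY_v}$ in place of $W_a$. We may do the same for the lower bound, because there each of the finitely many initial factors has expectation at least $1$, by the positivity of its coefficients and of $\E X(\ell)$.

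What remains are Euler products. The local factors for $W_q$ and $W^*$ are $1+\frac{q^2}{2p}+O(p^{-3/2})$ (or $1$, if $p\in R$) and $1+\frac{q^2-1}{2p}+O(p^{-3/2})$, respectively. For \eqref{eq:Wup}, put $a=q-2\in(-2,0]$ and $\vartheta=t\log p$. Up to errors with bounded sum, the logarithm of the factor at $p\notin R$ is
\[\frac{\frac12(a+2\cos\vartheta)^2+\cos2\vartheta}p\leq\frac{\frac12q^2+1+4(1-\cos\vartheta)}p.\]
We conclude by \eqref{eq:cos1}.
\end{proof}

\section{The frequency decomposition}\label{sec:freq}

In this section we split $S_d(x)$ into pieces and bound their weighted mean squares. We may assume that $x$ is an integer. Put $\theta=\delta/(20A+20)$ and $U=\min\{2x,D^\theta\}$. Fix a smooth probability density $\Psi$ supported in $[0,1]$, and let
\[S_d^*:=\int_0^1\Psi(u)S_d(xe^{u/U})\,\mathrm du.\]

\begin{lem}\label{lem:smooth}
We have $\frac1D\sum_{d\in\cF}|S_d(x)-S_d^*|^2\ll xD^{-\theta/2}$.
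\end{lem}
\begin{proof}
If $U=2x$, then $xe^{1/U}<x+1$ and the difference vanishes. Otherwise the difference is a sum over $x<n\leq x+y$ with bounded coefficients, where $y=2x/U\ge1$. For square-free $r$, this interval contains $O(1+y/\sqrt{xr})$ integers of the form $rk^2$. So it contains $O(y+y^2x^{-1}\log 3x)$ pairs whose product is a square. Now apply \eqref{eq:HB}.
\end{proof}

By Mellin inversion,
\begin{equation}\label{eq:mellin}
\frac{S_d^*}{\sqrt x}=\frac1{2\pi i}\int_{(0)}L(\tfrac12+\alpha,\chi_d)x^\alpha\mathcal M(\alpha)\,\mathrm d\alpha,\qquad\mathcal M(\alpha):=\frac{\int_0^1\Psi(u)e^{u(1/2+\alpha)/U}\mathrm du}{1/2+\alpha}.
\end{equation}
For $|\re\alpha|\leq\frac14$ and every $C$, we have $\mathcal M(\alpha)\ll_C(1+|\alpha|)^{-1}(1+|\alpha|/U)^{-C}$.

Let $j_0$ be a large absolute integer, let $c>0$ be small in terms of $q$, and put
\[J:=\max\{j_0,\lfloor\log(c\log10N)\rfloor\}.\]
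Apart from $\Theta$, the polynomials used for Theorem \ref{thm:upper} will have norm $\exp(O(e^J))$, with an implied constant independent of $c$. They are therefore short.

Put $g_j(\alpha)=\exp(e^{2j}\alpha^2)$ for $j\geq j_0$, and $g_{j_0-1}=1$. Let
\[h_j:=(g_{j-1}-g_j)\mathcal M\quad(j_0\leq j\leq J),\qquad h_*:=g_J\mathcal M.\]
Define $T_j(d)$ and $T_*(d)$ by replacing $\mathcal M$ with $h_j$ and $h_*$ in the contour integral \eqref{eq:mellin}. These numbers are real, and
\begin{equation}\label{eq:decomp}
S_d^*/\sqrt x=T_*(d)+\sum_{j_0\leq j\leq J}T_j(d).
\end{equation}

Fix $j$, and take $\lambda=e^j$ and $Q=e^\lambda$ in the definition of $W_a$. For $|\re\alpha|\leq1/\lambda$ we have
\begin{equation}\label{eq:h}
h_j(\alpha)\ll_C\nu(\lambda|\alpha|)\Big(1+\frac{|\alpha|}U\Big)^{-C},\qquad\nu(u):=\begin{cases}u^2e^{-u^2/10}&j>j_0,\\\min\{u^2,1/u\}&j=j_0.\end{cases}
\end{equation}
Let $0\leq m\leq J-j$ be an integer, and put $P=\exp(\lambda e^m)$, $\eta=1/\log P$ and $F^\sharp=F_P/F_Q$. For $u>0$, define a tilted expectation by
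\[\E_{R,u}f:=\frac{\E_R[f\,|F^\sharp(iu/\lambda)|^2]}{\E_R|F^\sharp(iu/\lambda)|^2}.\]
For $|\re\alpha|\le\eta$, the second and fourth moments of $|F^\sharp(\alpha)|$ under $\E_R$ are of the form $e^{O(m)}$, since each local factor is $1+O(1/p)$.

\begin{prop}\label{prop:meansquare}
Let $\Gamma$ be a nonnegative polynomial in the $X(p)$ with $Q<p\leq P$, such that $W_{q-2}\Gamma$ is short. Suppose that $0<q\le2$ and that, for all $R$,
\[\E_R\Gamma^2\ll1,\qquad\int_0^\infty\min\{u^2,u^{-3/2}\}\,\E_{R,u}\Gamma\,\mathrm du\lesssim\Delta.\]
Then
\[\langle W_{q-2}\Gamma\,T_j^2\rangle\ll\lambda^{q^2/2-1}\big(\Delta+e^{O(m)}N^{-\eta}\big)+D^{-\delta/2}.\]
Moreover, with $\lambda=e^J$ we have $\langle W_{q-2}T_*^2\rangle\ll\lambda^{q^2/2-1}$.
\end{prop}

\begin{proof}
Put $G=\Theta W_{q-2}\Gamma$. By positivity, we may replace the condition $d\in\cF$ by a smooth majorant $\Phi(|d|/D)$, and treat each sign separately. Write $T_j^2$ as a double integral over $\re\alpha=\eta/2$ and $\re\beta=\eta$, and apply Proposition \ref{prop:twisted}. Since $j_0$ is large, the error term contributes
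\[\ll D^{-\delta}\|G\|x^{2\eta}U^{2A+2}\ll D^{-\delta/2}.\]
In the main terms, change the sign of $\alpha$ or $\beta$ where it appears negated in $Z_\ell$. It suffices to bound, for $D/2\leq y\leq3D$ and each pair of signs $\epsilon_1,\epsilon_2$, the integral
\begin{equation}\label{eq:double}
\int_{(\epsilon_1\eta/2)}\int_{(\epsilon_2\eta)}h^{\epsilon_1}(\alpha)h^{\epsilon_2}(\beta)Z_G(\alpha,\beta)\,\mathrm d\beta\,\mathrm d\alpha,
\end{equation}
where $h^+(\alpha)=x^\alpha h_j(\alpha)$ and $h^-(\alpha)=(y/x)^\alpha\gamma(-\alpha)h_j(-\alpha)$.

For a uniform sign $\xi$, the mean of $(1-\xi a)^{-1}(1-\xi b)^{-1}$ is $(1+ab)(1-a^2)^{-1}(1-b^2)^{-1}$. Averaging over the signs at $p>P$ gives
\begin{equation}\label{eq:ZG}
Z_G(\alpha,\beta)=\zeta_P(1+2\alpha)\zeta_P(1+2\beta)\zeta_P(1+\alpha+\beta)\,\E\big[\Theta H\,\E_R[W_{q-2}\Gamma F_P(\alpha)F_P(\beta)]\big],
\end{equation}
where
\[H=\frac1{\zeta_P(2+2\alpha+2\beta)}\prod_{p\in R,\ p>P}\frac{(1-p^{-1-2\alpha})(1-p^{-1-2\beta})}{1+p^{-1-\alpha-\beta}}.\]
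The identity continues to $\re\alpha,\re\beta\geq-\frac18$, where $H\lesssim1$. In view of \eqref{eq:Theta}, we may fix $R$ and prove our bounds with $\lesssim$ in place of $\ll$.

The zero of $h_j$ at the origin cancels the poles at $\alpha=0$ and $\beta=0$. In \eqref{eq:double}, move $\alpha$ to the line $\re\alpha=0$, then $\beta$ to $\re\beta=-\eta$, and then $\alpha$ to $\re\alpha=-\eta$. The only pole crossed is $\beta=-\alpha$, in the second step and when $\epsilon_2=+$.

We first bound the residue. The residue of $\zeta_P$ at $1$ is $\asymp\eta$, so the contribution is
\[\lesssim\eta\int_0^\infty\nu(\lambda t)^2\,\E_R[W_{q-2}|F_Q(it)|^2]\cdot\E_{R,\lambda t}\Gamma\cdot\E_R|F^\sharp(it)|^2\cdot|\zeta_P(1+2it)|^2\,\mathrm dt.\]
Put $u=\lambda t$. The formula for the mean over a sign and \eqref{eq:zetaP} give
\[\E_R|F^\sharp(it)|^2\cdot|\zeta_P(1+2it)|^2\lesssim e^m|\zeta_Q(1+2it)|^2\ll e^m(1+1/u)^2\log^4(2+u).\]
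If $j>j_0$, we bound $\E_R[W_{q-2}|F_Q|^2]$ by \eqref{eq:Wup}. If $j=j_0$, then $\lambda\asymp1$ and this expectation is $O(1)$. In both cases, since $\eta e^m=1/\lambda$, the residue contributes
\[\lesssim\lambda^{q^2/2-1}\int_0^\infty\min\{u^2,u^{-3/2}\}\,\E_{R,u}\Gamma\,\mathrm du\lesssim\lambda^{q^2/2-1}\Delta.\]

Next we bound the shifted integral. For $\alpha=-\eta+it$ we have
\[h^\pm(\alpha)\ll(N\tau)^{-\eta/2}\nu(\lambda|\alpha|).\]
For $h^-$ this follows from $\gamma(-\alpha)\ll\tau^{-\eta}$, and for $h^+$ it follows from \eqref{eq:h} and $U\leq2x$. By \eqref{eq:zetaP}, \eqref{eq:ZG} and the Cauchy--Schwarz inequality, the shifted integral contributes
\[\lesssim N^{-\eta}\Big(\int_{\mathbb R}\nu(\lambda|\alpha|)\big(\E_R[W_{q-2}|F_Q(\alpha)|^2]\,\E_R[\Gamma|F^\sharp(\alpha)|^2]\big)^{1/2}\tau^{-\eta/3}\log^4\tau\,\mathrm dt\Big)^2.\]
Here $\E_R[\Gamma|F^\sharp(\alpha)|^2]\ll e^{O(m)}$, because $\E_R\Gamma^2\ll1$. If $j>j_0$, then \eqref{eq:Wup} bounds the whole expression by $\lesssim N^{-\eta}e^{O(m)}\lambda^{q^2/2-1}$. If $j=j_0$, the same bound follows from $\int\tau^{-1-\eta/3}\log^4\tau\,\mathrm dt\ll\eta^{-5}\ll e^{5m}$. This proves the first assertion.

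For $T_*$, take $j=J$, $m=0$ and $\Gamma=1$, so that $N^\eta\ll1$. Start from the lines $(\re\alpha,\re\beta)=(\eta/2,\eta)$ if $x\leq\sqrt D$, and from $(-\eta/2,-\eta)$ otherwise. The error term of Proposition \ref{prop:twisted} is negligible as before. On these lines $x^\alpha\ll1$, $(x/y)^\alpha\gamma(\alpha)\ll\tau$ and $h_*(\alpha)\ll e^{-\lambda^2t^2}$, and similarly for $\beta$. Each argument of $\zeta_P$ in the four main terms is at distance at least $\eta/2$ from $1$. Taking absolute values and using \eqref{eq:zetaP} and \eqref{eq:Wup}, we obtain
\[\langle W_{q-2}T_*^2\rangle\ll\lambda^{q^2/2+1}\Big(\int_{\mathbb R}e^{-\lambda^2t^2}(1+\lambda|t|)^{O(1)}\mathrm dt\Big)^2\ll\lambda^{q^2/2-1}.\qedhere\]
\end{proof}

\section{The upper bounds}\label{sec:upper}

Let $0<q\leq2$. By \eqref{eq:Wup} and H\"older's inequality, for any $\mathcal A\subseteq\cF$ and any real function $T$ on $\cF$,
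\begin{equation}\label{eq:holder}
\langle\one_{\mathcal A}|T|^q\rangle\ll\langle\one_{\mathcal A}W_{q-2}T^2\rangle^{q/2}\langle\one_{\mathcal A}W_q\rangle^{1-q/2}.
\end{equation}
By \eqref{eq:transfer} and Lemma \ref{lem:W}, we have $\langle W_q\rangle\ll\lambda^{q^2/2}$. Thus Proposition \ref{prop:meansquare}, with $m=0$ and $\Gamma=1$, gives
\begin{equation}\label{eq:basic}
\langle|T_j|^q\rangle\ll e^{jq(q-1)/2},\qquad\langle|T_*|^q\rangle\ll e^{Jq(q-1)/2}.
\end{equation}
This suffices when $q>1$. For $q\leq1$ we need a further saving from the primes above $Q$.

\subsection{A barrier for the intermediate primes}
Take $m=\lfloor(J-j)/20\rfloor$, and suppose that $m$ exceeds a large constant. For integers $1\leq i,a\leq m$ and for $u>0$, define
\[V_i(u):=\sum_{Q<p\leq\exp(\lambda e^i)}\frac{X(p)\cos(u\lambda^{-1}\log p)}{\sqrt p},\qquad b_i(u):=i+a+i^{1/4}+C_1\Lambda(u),\]
where $C_1$ is a constant chosen below. Let $\cG_a$ be the set of $d\in\cF$ at which $|V_i(u)|\leq b_i(u)$ for all $i\leq m$ and all $u\in[1/m,m]$. These sets increase with $a$, and we put $\cG_0=\emptyset$. By \eqref{eq:cos2},
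\begin{equation}\label{eq:variance}
\sum_{Q<p\leq\exp(\lambda e^i)}\frac{\cos^2(u\lambda^{-1}\log p)}p=\frac i2+O(\Lambda(u)).
\end{equation}

\begin{lem}\label{lem:bad}
For $0\leq a\leq m$, we have $\langle\one_{\cF\setminus\cG_a}W_q\rangle\ll\lambda^{q^2/2}e^{-a}$.
\end{lem}
\begin{proof}
The case $a=0$ was noted above. Let $a\geq1$, and fix $i$ and an interval $I=[e^r,e^{r+1}]$, with $r\in\mathbb Z$, which meets $[1/m,m]$. On $I$, the sum \eqref{eq:variance} is at most $\sigma^2:=i/2+C_0(1+|r|)$, for an absolute $C_0\geq1$. Take $C_1=2C_0+2$. Then on $I$ we have
\[b_i(u)\geq b:=i+a+i^{1/4}+(C_0+1)(1+|r|).\]
Let $n=i+2a+2|r|+\lfloor i^{1/4}\rfloor$. Then $n\ll m$ and $n\leq2b-2\sigma^2\leq b^2/(2\sigma^2)$.

The polynomials $W_qV_i(u)^{2n}$ and $W_qV_i'(u)^{2n}$ have norm $\exp(O(m\lambda e^m))$, so they are short. We apply \eqref{eq:transfer} and Khintchine's inequality, in the form $\E(\sum c_k\xi_k)^{2n}\leq(2n-1)!!\,(\sum c_k^2)^n$ for independent uniform signs $\xi_k$. For $u\in I$ this gives
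\[\langle W_qV_i(u)^{2n}\rangle\ll\lambda^{q^2/2}(2n/e)^n\sigma^{2n},\qquad\langle W_qV_i'(u)^{2n}\rangle\ll\lambda^{q^2/2}(2n/e)^n(Ce^i)^{2n},\]
with $C$ absolute. Now $\sup_IV_i^{2n}\leq V_i(e^r)^{2n}+2n\int_I|V_i|^{2n-1}|V_i'|\,\mathrm du$. By the inequalities of Markov and H\"older,
\[\langle W_q\one_{\sup_I|V_i|>b}\rangle\ll\lambda^{q^2/2}ne^{i+|r|}\Big(\frac{2n\sigma^2}{eb^2}\Big)^n\leq\lambda^{q^2/2}ne^{i+|r|-n}.\]
The sum of this over $i$ and $r$ is $\ll\lambda^{q^2/2}ae^{-2a}$.
\end{proof}

\begin{lem}\label{lem:good}
For $1\leq a\leq m$, we have $\langle\one_{\cG_a}W_{q-2}T_j^2\rangle\ll\lambda^{q^2/2-1}a/\sqrt m$.
\end{lem}
\begin{proof}
We first majorize $\one_{\cG_a}$ by a polynomial. Choose a set $\mathcal N$ of $O(me^m)$ points of $[1/m,m]$ such that every point of this interval is within $e^{-m}$ of $\mathcal N$. The vector $\mathbf V=(V_i(u))_{i\leq m,\,u\in\mathcal N}$ has at most $e^{2m}$ coordinates.

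Let $\psi$ be the convolution of $\one_{(-\infty,1]}$ with the Fej\'er kernel of exponential type $e^{3m}$. Then $0\leq\psi\leq1$. Moreover $\psi(y)=1-O(e^{-3m})$ for $y\leq0$, and $\psi(y)\ll e^{-3m}$ for $y\geq2$. By Bernstein's inequality, $|\psi^{(k)}|\leq e^{3mk}$. Put
\[\phi:=\prod_{i\leq m}\prod_{u\in\mathcal N}\psi\big(V_i(u)-b_i(u)\big),\qquad K:=\lceil e^{12m}\rceil.\]
Regard $\phi$ as a function of $\mathbf V$, and let $\phi_K$ be its Taylor polynomial at $0$ of degree less than $K$. With $|\mathbf V|_1$ denoting the sum of the absolute values of the coordinates,
\begin{equation}\label{eq:taylor}
|\phi-\phi_K|\leq\big(e^{3m+1}|\mathbf V|_1/K\big)^K.
\end{equation}

Take $\Gamma=\phi_K^2$. Its norm is at most $\exp(O(K\log P))\le\exp(O(\lambda e^{13m}))$, so $W_{q-2}\Gamma$ is short. On $\cG_a$ we have $\phi\geq\frac12$ and $|\mathbf V|_1\ll me^{2m}$. Hence $\Gamma\gg1$ there, by \eqref{eq:taylor}.

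We now check the hypotheses of Proposition \ref{prop:meansquare}. By Khintchine's inequality, the $L^{4K}$ norm of $|\mathbf V|_1$ under $\E_R$ is $O(e^{2m}\sqrt{Km})$. So \eqref{eq:taylor} gives $\E_R(\phi-\phi_K)^4\leq e^{-K}$. It follows that $\E_R\Gamma^2\ll1$ and, by the Cauchy--Schwarz inequality, that
\[\E_{R,u}\Gamma\ll\E_{R,u}\phi^2+e^{O(m)-K/2}\ll1\qquad(u>0).\]
For $u\in[1/m,m]$, let $u'$ be a nearest point of $\mathcal N$. Then we have more precisely
\begin{equation}\label{eq:tilted}
\E_{R,u}\Gamma\ll\mathbb P_{R,u}\big(V_i(u')\leq b_i(u')+2\text{ for all }i\leq m\big)+e^{-m},
\end{equation}
where $\mathbb P_{R,u}$ is the probability measure attached to $\E_{R,u}$.

Under $\mathbb P_{R,u}$, the $X(p)$ with $Q<p\le P$ and $p\notin R$ are independent signs of mean
\[\frac{2\sqrt p}{p+1}\cos(u\lambda^{-1}\log p).\]
We have $\Lambda(u')\ll\Lambda(u)$ and $|u-u'|\lambda^{-1}\sum_{p\leq P}\frac{\log p}p\ll1$. So \eqref{eq:variance} shows that $V_i(u')$ has mean $i+O(\Lambda(u)+\rho)$ and variance $i/2+O(\Lambda(u)+\rho)$. Its centered increments in $i$ are independent and have bounded fourth moments.

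Apply Lemma \ref{lem:ballot} with $a+C(\Lambda(u)+\rho)$ in place of $a$, for a large constant $C$. This bounds \eqref{eq:tilted} by $O((a+\Lambda(u)+\rho)/\sqrt m)$. The values $u\notin[1/m,m]$ contribute $O(1/\sqrt m)$ to the integral in Proposition \ref{prop:meansquare}, so we may take $\Delta=a/\sqrt m$. Finally, $\eta\log N\geq e^{J-j-m}\geq e^{19m}$, and so the other terms in that proposition are negligible.
\end{proof}

\subsection{Summing the frequency ranges}
We can now assemble the pieces.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
If $1<q\leq2$, then \eqref{eq:decomp}, \eqref{eq:basic} and Minkowski's inequality give
\[\langle|S^*/\sqrt x|^q\rangle\ll e^{Jq(q-1)/2}.\]

Let $0<q\leq1$, and suppose first that $m=\lfloor(J-j)/20\rfloor$ is large. Apply \eqref{eq:holder} to each set $\cG_a\setminus\cG_{a-1}$, using Lemmas \ref{lem:bad} and \ref{lem:good}. Apply it also to $\cF\setminus\cG_m$, using Lemma \ref{lem:bad} and the bound $\langle W_{q-2}T_j^2\rangle\ll\lambda^{q^2/2-1}$. We obtain
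\[\langle|T_j|^q\rangle\ll\lambda^{q(q-1)/2}\Big(\sum_{a=1}^m\Big(\frac a{\sqrt m}\Big)^{q/2}e^{-a/2}+e^{-m/2}\Big)\ll\frac{e^{-jq(1-q)/2}}{(J-j+1)^{q/4}}.\]
When $m$ is bounded, the final estimate follows from \eqref{eq:basic}. Since $|\cdot|^q$ is subadditive, \eqref{eq:decomp} yields
\[\langle|S^*/\sqrt x|^q\rangle\ll\sum_{j_0\leq j\leq J}\frac{e^{-jq(1-q)/2}}{(J-j+1)^{q/4}}\ll\begin{cases}J^{-q/4}&q<1,\\J^{3/4}&q=1.\end{cases}\]

We have $e^J\asymp\log10N$ and $J\asymp\log\log10N$. Thus $\langle|S^*|^q\rangle\ll x^{q/2}\mathcal E_q(N)$ in all cases. Taking $\Theta=1$ gives the first bound of the theorem for $S^*$. Each Legendre symbol $\left(\frac\cdot p\right)$ with $D<p\leq2D$ equals $\chi_d$ for some $d=\pm p\in\cF$, so the weight of Lemma \ref{lem:sieve} gives the second. By Lemma \ref{lem:smooth}, the mean square of $S_d(x)-S_d^*$ over either family is $O(xD^{-\theta/2}\log D)$. H\"older's inequality then allows us to replace $S_d^*$ by $S_d(x)$.
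\end{proof}

\section{The lower bounds}\label{sec:lower}

In this section we correlate $S_d(x)$ with the polynomial $W^*$. We use only negative discriminants, since for them the dual sum has nonnegative coefficients.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
As before, we may assume that $x$ is an integer. Let $\lambda=c\log N$, with $c>0$ small. If $\lambda<4$, take $W^*=W_q=1$ and read $\lambda$ as $1$ below. Then $W^*$ has nonnegative coefficients, involves only $\ell\leq N$, and satisfies $\|W^*\|\leq D^{\theta/8}$. Also $W_q$ is short. We claim that
\begin{equation}\label{eq:corr}
\frac1D\sum_{d\in\cF,\ d<0}S_d(x)W^*(d)\gg\sqrt x\,\lambda^{(q^2-1)/2}.
\end{equation}
By Lemma \ref{lem:smooth}, replacing $S_d(x)$ by $S_d^*$ changes the left-hand side by $o(\sqrt x)$.

If $x\leq D^{3/5}$, put $z=x$. Then $S_d^*=\sum_{n\leq3x}a(n)\chi_d(n)$, where $0\leq a(n)\leq1$ and $a(n)=1$ for $n\leq x$. When we apply \eqref{eq:orth}, the error terms contribute
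\[\ll D^{-1/2}x^{5/4}\|W^*\|\log D=o(\sqrt x).\]

If $x>D^{3/5}$, put $z=D/x$. For $d<0$, P\'olya's Fourier expansion \cite[Section 9.4]{MV} gives $S_d^*=\sum_{n\leq D}a(n,|d|)\chi_d(n)+O(\log D)$, where
\[a(n,y)=\frac{\sqrt y}{\pi n}\int_0^1\Psi(u)\Big(1-\cos\frac{2\pi nxe^{u/U}}y\Big)\mathrm du\geq0.\]
Integration by parts in $u$ shows that $y\,\partial_ya(n,y)\ll U\sqrt y/n$. We apply \eqref{eq:orth} with partial summation, and the error terms contribute
\[\ll UD^{1/4}\|W^*\|\log D=o(\sqrt x).\]
In this case, let $a(n)$ be the mean of $a(n,y)$ over $D\leq y\leq2D$.

In both cases, the left-hand side of \eqref{eq:corr} equals
\[\frac3{\pi^2}\sum_na(n)\,\E[W^*X(n)]+o(\sqrt x).\]
Here every term is nonnegative, $z\geq N$, and $a(n)\gg\sqrt{x/z}$ for $z/4\leq n\leq z$. Write $n=rk^2$ with $r$ square-free. Then $\E[W^*X(rk^2)]\geq\frac{\varphi(k)}k\E[W^*X(r)]$, where $\varphi$ is Euler's function. The last expectation vanishes unless $r\leq N$ and all prime factors of $r$ are at most $Q=e^\lambda$. For such $r$, the sum of $\varphi(k)/k$ over $z/4\leq rk^2\leq z$ is $\gg\sqrt{z/r}$. Hence the main term is
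\[\gg\sqrt x\sum_{r}\frac{\mu^2(r)\,\E[W^*X(r)]}{\sqrt r}=\sqrt x\,\E\Big[W^*\prod_{p\leq Q}\Big(1+\frac{X(p)}{\sqrt p}\Big)\Big],\]
and \eqref{eq:corr} follows from \eqref{eq:Wlow}.

Finally, Lemma \ref{lem:W} and \eqref{eq:transfer} with $\Theta=1$ show that the mean of $(W^*)^{q/(q-1)}$ over $\cF$ is $O(\lambda^{q^2/2})$. By \eqref{eq:corr} and H\"older's inequality,
\[M_q(x;D)\gg x^{q/2}\lambda^{q(q^2-1)/2-q^2(q-1)/2}=x^{q/2}\lambda^{q(q-1)/2}.\]
Since $\lambda\asymp\log10N$, this is the required lower bound. The order of magnitude for $1<q\leq2$ follows on combining it with Theorem \ref{thm:upper}.
\end{proof}

\end{document}
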